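\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\qed}{\hfill{\rule{7pt}{7pt}}\smallskip}
\newcommand{\cO}{{\cal O}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cW}{{\cal W}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Sw}{{\rm Sw}}
\newcommand{\rsw}{{\rm rsw}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\tW}{\widetilde W}
\newcommand{\tT}{\widetilde T}

\begin{document}

\title{The Swan class of a clean sheaf\\ on a variety over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Swan class of an \'etale sheaf with clean ramification on a regular proper scheme of any dimension over a complete discrete valuation ring with perfect residue field. It is given by the Chern classes of the logarithmic cotangent sheaf and the slopes of the sheaf in codimension one. In rank 1 this is the formula conjectured by Kato and Saito and proved by them for arithmetic surfaces. In mixed characteristic it gives an explicit formula for the Swan conductor of the cohomology, for clean sheaves of any rank.

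For a clean character on a log smooth scheme, we also determine the ramification breaks of the cohomology from the zeros of the refined Swan conductor, when these zeros are isolated and avoid the crossings of the closed fiber.
\end{abstract}

\section*{Introduction}

\subsection*{0.1. The goal of this paper}

Throughout, $K$ is a complete discretely valued field whose residue field $k$ is perfect of characteristic $p>0$. We write $S=\Spec\cO_K$ and fix a uniformizer $\pi$. Coefficients lie in $\Lambda=\bar{\mathbb F}_\ell$, where $\ell\ne p$. Let $X$ be a connected regular scheme of dimension $n$, proper and flat over $S$. Let $D=\bigcup_iD_i$ be a divisor with simple normal crossings and put
$$U=X\setminus D,\qquad \Omega=\Omega^1_{X/S}(\log D).$$
Let $\cF$ be a locally constant $\Lambda$-sheaf of rank $m$ on $U$, and let $E$ be the union of the $D_i$ along which $\cF$ is wildly ramified. We assume that $E$ lies in the closed fiber $X_k$. This is automatic if ${\rm char}\,K=0$. The restriction $\Omega|_E$ is then locally free of rank $n$.

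Kato and Saito \cite{KS} attach to $\cF$ a $0$-cycle class, the Swan class. We denote its component on the model $X$ by $\Sw_X\cF\in CH_0(E)\otimes\Q(\zeta_{p^\infty})$. If ${\rm char}\,K=0$ and $U\subset X_K$, they prove
$$\Sw_KH^*_c(U_{\bar K},\cF)=m\cdot\Sw_KH^*_c(U_{\bar K},\Lambda)+\deg\Sw_X\cF\leqno{(0.1)}$$
for the alternating sums of the Swan conductors. The Swan class is defined by intersecting graphs on an alteration of a Galois covering that trivializes $\cF$. To use (0.1) as one uses the Grothendieck--Ogg--Shafarevich formula, one must express it through the ramification of $\cF$ along the $D_i$.

For a sheaf of rank 1 with clean ramification, Kato \cite{K2} defined a candidate $c_\cF$. Its equality with the Swan class is \cite[Conjecture 8.3.1]{KS}. We prove this equality in every dimension and extend it to clean sheaves of every rank.

\subsection*{0.2. Clean sheaves}

Suppose first that $\cF$ has rank 1. Its Swan conductors $r_i$ along the $D_i$ form a divisor $R=\sum r_iD_i$. Its refined Swan conductors form a section of $\Omega(R)|_E$. The sheaf is {\it clean} if this section vanishes nowhere, and Kato's class is
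$$c_\cF=\{c(\Omega)^*(1+R)^{-1}R\}_{\dim0}=(-1)^{n-1}\sum_{q=1}^nc_{n-q}(\Omega)\cap R^q.$$

In higher rank we use the logarithmic ramification groups of Abbes and Saito, and follow the pattern of their definition in positive characteristic \cite{AS5}. A sheaf is clean if, \'etale locally on $X$, it is a direct sum of sheaves that have one slope along each $D_i$ and whose refined Swan conductors do not vanish (Definition \ref{dfclean}). Locally it then has $m$ slope divisors, with rational coefficients. These need not be defined globally, but the sum of their $q$-th powers is a global class $\rho_q\in CH_{n-q}(E)_\Q$. We put
$$c_\cF=(-1)^{n-1}\sum_{q=1}^nc_{n-q}(\Omega)\cap\rho_q\ \in CH_0(E)_\Q.\leqno{(0.2)}$$
Formally, $c_\cF$ is $(-1)^{n-1}$ times the sum of $c_n(\Omega(R))-c_n(\Omega)$ over the slope divisors $R$.

\subsection*{0.3. The Swan class and the conductor}

\noindent{\bf Theorem 1} (Theorem \ref{thmmain})
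{\em If $\cF$ is clean on $X$, then $\Sw_X\cF=c_\cF$.}

\medskip
There is no restriction on $p$, on ${\rm char}\,K$, on the monodromy group or on the multiplicities of $X_k$. Combining Theorem 1 with (0.1) gives the following.

\medskip
\noindent{\bf Theorem 2} (Corollary \ref{corcond})
{\em Assume that ${\rm char}\,K=0$, that $U\subset X_K$ and that $\cF$ is clean on $X$. Then}
$$\Sw_KH^*_c(U_{\bar K},\cF)=m\cdot\Sw_KH^*_c(U_{\bar K},\Lambda)+(-1)^{n-1}\sum_{q=1}^n\deg\bigl(c_{n-q}(\Omega)\cap\rho_q\bigr).$$

The first term on the right is the subject of Bloch's conductor formula; see \cite{KS1} and \cite[Section 7.5]{KS}. Both theorems apply to a $\bar\Q_\ell$-sheaf through its reduction modulo $\ell$.

\subsection*{0.4. The breaks of the cohomology}

Theorem 2 can be applied to twists of $\cF$, and so it gives more than the conductor. Assume that ${\rm char}\,K=0$, that $k$ is algebraically closed, that $U\subset X_K$ and that $(X,D)$ is log smooth over $S$. Let $\cF$ be clean of rank 1. Let $\bar\omega$ be the image of its refined Swan conductor in the relative logarithmic differentials. For an isolated zero $x$ of $\bar\omega$ lying on a single component $D_i$ of $X_k=\sum m_iD_i$, put
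$$s(x)=r_i/m_i,\qquad \mu(x)=m_i\cdot(\text{the multiplicity of the zero of $\bar\omega|_{D_i}$ at $x$}).$$

\noindent{\bf Theorem 3} (Theorem \ref{thmbreak})
{\em Assume that all zeros of $\bar\omega$ are of this kind. For $s>0$, the parts of break $s$ of the cohomology satisfy}
$$\sum_q(-1)^{q-(n-1)}\dim H^q_c(U_{\bar K},\cF)^{(s)}=\sum_{s(x)=s}\mu(x).$$

This is an arithmetic counterpart, in any dimension, of the stationary phase formulas for the local Fourier transform \cite{La}, \cite{AS4}.

\subsection*{0.5. Earlier work and the method}

For ${\rm char}\,K=0$, Theorem 1 is proved in \cite[Section 8.3]{KS} for characters if $n=2$, and for characters of order $p$ under further assumptions. That proof climbs a tower of coverings of degree $p$ and needs a clean regular model at each level. Ooe \cite{O} studies a characteristic cycle in the same two-dimensional situation. Over a perfect field, the analogous formula for the cohomological characteristic class is due to Abbes and Saito in rank 1 \cite{AS3} and to Saito for isoclinic sheaves \cite{S1}. The formula for all clean sheaves is conjectured there in \cite{AS5}. Conductor formulas in equal characteristic are due to Tsushima \cite{T} and Hu \cite{Hu}. Leal \cite{Le} used twists and the Kato--Saito formula to bound the breaks of the cohomology of curves.

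From \cite{AS3} and \cite{S1} we take the basic mechanism. On a suitable dilatation of $X\times_kX$ along the diagonal, the ramified covering becomes \'etale and restricts to an Artin--Schreier covering of the tangent spaces. In mixed characteristic there is no product over $k$, and $X\times_SX$ lacks one dimension. We supply it as follows. Let $Z$ be a regular alteration trivializing $\cF$. By Jouanolou's device \cite{J}, some tower of affine space bundles $T\to Z$ is, near the wild locus, a hypersurface in a smooth $S$-scheme $\tT$. Passing from $Z$ to $T$ does not change Chow groups. By an observation of Hochster \cite{Ho}, the localized intersection product of \cite{KS} becomes an ordinary intersection product on $Z\times_S\tT$. The scheme $X\times_S\tT$ then takes the place of $X\times_kX$.

Two more steps are needed. The alteration has exceptional divisors, along which ramification groups give no information; we control them by a purity theorem. The slope divisors of a sheaf of higher rank exist only locally; we pass through them one at a time, by a d\'evissage in Chow groups.

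We state what is not proved. Cleanliness is a hypothesis, and we do not prove Kato's conjecture that it can be achieved by blowing up. Theorem 1 is an equality with rational coefficients on the given model $X$. Conjecture 8.3.1 of \cite{KS} is written in a projective limit over models; we read it on $X$, which is where $c_\cF$ is defined when $n>2$. Theorems 2 and 3 concern alternating sums and not the individual cohomology groups.

\subsection*{0.6. Organization of this paper}

Section \ref{sclean} defines clean sheaves and the class $c_\cF$. Section \ref{sdil} studies the covering on a dilatation. Section \ref{sord} rewrites the Swan class as an ordinary intersection product. Theorems 1 and 2 are proved in Section \ref{scomp}, and Theorem 3 in Section \ref{sbreak}.

Chow groups have coefficients in $\Q(\zeta_{p^\infty})$. For schemes of finite type over $S$ we use the refined Gysin maps of \cite[Chapter 6 and Section 20.1]{F}.

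\section{Clean sheaves}\label{sclean}

We recall the facts on ramification groups that we need in Section \ref{ssram}. We define cleanliness in Section \ref{ssdef}, and choose an alteration on which the slope divisors are ordered in Section \ref{ssalt}.

Let $V\to U$ be the connected Galois covering on which $\cF$ is given by a faithful representation $M$ of the Galois group $G$. Let $Y$ be the normalization of $X$ in $V$. We fix an injection ${\mathbb F}_p\to\Lambda^\times$.

\subsection{Ramification groups}\label{ssram}

Let $\eta$ be a prime divisor of $Y$ above a component $D_i\subset X_k$. Let $L/K_i$ be the corresponding extension of complete fields, and $F_i$ the residue field of $K_i$. The space $\Omega\otimes F_i$ is the space of logarithmic differentials of $F_i$ \cite[Section 8.2]{KS}. We write $G^r_\eta\subset G$ for the logarithmic ramification groups \cite{AS1}. The wild inertia group is $G_\eta^{0+}$. A representation has {\it slope} $r>0$ at $\eta$ if $G^{r+}_\eta$ acts trivially and $G^r_\eta$ has no non-zero invariants. It has slope $0$ if it is tame. For a rational number $r>0$, put
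$$\Theta^{(r)}={\rm Hom}_{F_i}(\Omega\otimes F_i,\ {\mathfrak m}_{\bar K_i}^r/{\mathfrak m}_{\bar K_i}^{r+}),$$
regarded as an affine space over $\bar F_i$.

We use the following description; see \cite[Section 5]{AS2}, \cite[Section 1]{S1} and \cite[Section 1]{S2}. There are smooth schemes $P_0$ and $Q_0$ over $W(k)$, or over $k$ if ${\rm char}\,K=p$, each with a smooth divisor. There are a finite flat morphism $Q_0\to P_0$, pulling back the divisor to a multiple of the divisor, and a morphism $\Spec\cO_{K_i}\to P_0$. Their fiber product is $\Spec\cO_L$, the divisors cut out the closed points, and $\Omega^1_{P_0}(\log)\otimes F_i\to\Omega\otimes F_i$ is an isomorphism.

The log product $P$ of $P_0$ and $\Spec\cO_{K_i}$ is smooth over $\cO_{K_i}$ and has a section. For a sufficiently large finite Galois extension $K'\supset L$ of $K_i$, let $P^{(r)}$ be the dilatation of $P_{\cO_{K'}}$ along this section modulo ${\mathfrak m}^r$. Its geometric closed fiber is $\Theta^{(r)}$. Let $Q^{(r)}$ be the normalization of $Q_0\times_{P_0}P^{(r)}$.

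\begin{thm}[{\cite[Theorem 5.12]{AS2}, \cite[Theorem 1.24]{S1}, \cite[Theorem 2]{S2}}]\label{thmAS}
Assume $G_\eta^{r+}=1$.

{\rm 1.} The geometric closed fiber of $Q^{(r)}$ is finite \'etale over $\Theta^{(r)}$. Specialization identifies ${\rm Hom}_{K_i}(L,K')$ with its fiber at the origin.

{\rm 2.} The group $G_\eta^r$ is killed by $p$ and central in $G_\eta^{0+}$. The monodromy of the covering in {\rm 1} is a surjection $\pi_1(\Theta^{(r)},0)\to G^r_\eta$. Its composite with a character $\psi\colon G_\eta^r\to{\mathbb F}_p$ is given by an equation $t^p-t=\rsw\,\psi$, where $\rsw\,\psi$ is a linear form on $\Theta^{(r)}$.
\end{thm}

In rank 1, the slope and the form $\rsw$ agree with the Swan conductor and the refined Swan conductor of Kato \cite{K1}, by \cite[Theorems 1.3 and 1.5]{KS3}.

\subsection{Cleanliness and the class $c_\cF$}\label{ssdef}

For $y\in Y$, let $I_y\subset G$ be the inertia group. Let $P_y\subset I_y$ be the normal subgroup generated by the groups $G_\eta^{0+}$ for the prime divisors $\eta$ through $y$.

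Let $R=\sum r_iD_i$ be an effective $\Q$-divisor. Take a root of a local equation of an integral multiple of $R$, and call it a {\it local equation} of $R$. It gives a basis of ${\mathfrak m}_{\bar K_i}^{r_i}/{\mathfrak m}_{\bar K_i}^{r_i+}$. By this basis we regard a linear form on $\Theta^{(r_i)}$ as an element of $\Omega\otimes\bar F_i$.

\begin{df}\label{dfclean}
The sheaf $\cF$ is {\rm clean} on $X$ if the following holds for every $y\in Y$, with image $x\in X$. There is a decomposition $M=\bigoplus_RM_{y,R}$ into representations of $I_y$, indexed by effective $\Q$-divisors $R=\sum_{x\in D_i}r_iD_i$. For every prime divisor $\eta\ni y$ above a component $D_i$, it satisfies:
\begin{itemize}
\item[\rm(a)] $M_{y,R}$ has slope $r_i$ at $\eta$.
\item[\rm(b)] If $r_i>0$, let $\psi$ be a character of $G_\eta^{r_i}$ occurring in $M_{y,R}$. Regard $\rsw\,\psi$ as an element of $\Omega\otimes\bar F_i$ by a local equation of $R$. Then it is a regular and non-vanishing section of $\Omega$ at the points above $y$ of the normalization of $\eta$ in $\bar F_i$.
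\end{itemize}
\end{df}

In rank 1 this is Kato's condition \cite[Definition 8.2.1]{KS}. Assume that $\cF$ is clean. By (a), $M_{y,R}$ is the intersection of the slope subspaces of $M$ for the divisors $\eta\ni y$. So if $y'$ is a specialization of $y$, then
\begin{equation}
M_{y,R}=\bigoplus_{R'}M_{y',R'},\label{eqspec}
\end{equation}
where $R'$ runs through the divisors that agree with $R$ near $x$.

For a sequence of indices $(i_1,\dots,i_q)$, the function
$$x\mapsto\sum_R\dim M_{y,R}\cdot r_{i_1}\cdots r_{i_q}$$
is therefore locally constant on $D_{i_1}\cap\dots\cap D_{i_q}$. It is zero unless all these components lie in $E$. Multiply the refined intersection product $D_{i_1}\cdots D_{i_q}$ by this function and sum over all sequences. This defines $\rho_q\in CH_{n-q}(E)$, and (0.2) defines $c_\cF$. If $\cF$ has a single slope divisor $R$, then $\rho_q=mR^q$.

\subsection{An alteration}\label{ssalt}

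By de Jong's theorem \cite[Theorem 6.5]{dJ}, there is an alteration $g\colon Z\to Y$ with the following properties. We write $h\colon Z\to X$ for the composite.
\begin{itemize}
\item[(i)] $Z$ is connected, regular and projective over $S$. The set $h^{-1}(D)$ is a divisor $D'=\bigcup_aD'_a$ with simple normal crossings.
\item[(ii)] Each of the finitely many divisors $R$ of Definition \ref{dfclean} has, locally on $X$, a local equation in the function field of $Z$. In particular $h^*R$ is integral and comes from a Cartier divisor on the Stein factorization of $h$.
\item[(iii)] Any two of the divisors $h^*R$ are comparable locally on $Z$.
\end{itemize}
For (iii), first blow up the ideals $\cO(-R)+\cO(-R')$ on a finite covering that satisfies (ii). We may also require $Z$ to dominate any given compactification of $V$.

For $z\in Z$ we always write $y=g(z)$. List the germs at $z$ of the divisors $h^*R$ in decreasing order, each with multiplicity $\dim M_{y,R}$. By (\ref{eqspec}) these germs glue to divisors
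\begin{equation}
R_1\ge R_2\ge\dots\ge R_m\ge R_{m+1}=0\label{eqRj}
\end{equation}
on $Z$. The support of $R_1$ is $E_Z=h^{-1}(E)$. Expanding in products of the $D'_a$ and using the projection formula, we get
\begin{equation}
h_*\sum_{j=1}^mR_j^q=[Z:X]\cdot\rho_q\qquad\text{in }CH_{n-q}(E).\label{eqrho}
\end{equation}

\section{Thickenings and dilatations}\label{sdil}

We construct dilatations in Section \ref{ssthick}. We describe the covering on them at the generic points of $D$ in Section \ref{ssgen}, and at all points in Sections \ref{sspur} and \ref{ssfib}. Until Corollary \ref{corloc} we use only that $Z$ is proper over $X$, and not that $X$ is proper. So the results apply to \'etale neighborhoods in $X$.

\subsection{Log products with a thickening}\label{ssthick}

A {\it thickening} of $Z$ is a closed immersion into a smooth $S$-scheme $A$, together with divisors $\widetilde D'_a\subset A$ that have simple normal crossings relative to $S$ and cut out the $D'_a$. One exists. Embed $Z$ in a product of projective spaces to which the line bundles $\cO(D'_a)$ extend, and let $A$ be the total space of their direct sum.

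Let $t_i$ and $s_a$ be local equations of $D_i$ and $\widetilde D'_a$, and write $h^*D_i=\sum e_{ia}D'_a$. Let
$$W=(X\times_SA)^\sim$$
be the log product for the families $(D_i)$ and $(\sum_ae_{ia}\widetilde D'_a)$ \cite[Section 1.3]{KS}. Locally it is obtained from $X\times_SA$ by adjoining units $v_i$ with $t_i=v_i\prod s_a^{e_{ia}}$. These equations show that $W$ is regular and that the $s_a$ define a divisor with simple normal crossings on it. We call this divisor the {\it boundary}.

The graph of $h$ lifts to a regular immersion $\delta\colon Z\to W$. Let $J$ be its ideal and $\cN$ its normal bundle. Restriction to $(X\times_SZ)^\sim\subset W$ gives a surjection
\begin{equation}
\cN^\vee\to h^*\Omega.\label{eqN}
\end{equation}

Let $R$ be an effective divisor on $Z$ supported on $D'\cap Z_k$, and let $s^R$ be the monomial in the $s_a$ defining it. The {\it dilatation} $W^R$ is $\Spec\cO_W[J/s^R]$. Local generators $u_b$ of $J$ and the $s_a$ form part of a regular system of parameters, and $W^R$ is given by the equations $u_b=s^Rw_b$. Hence $W^R$ is regular and its boundary has simple normal crossings. The immersion $\delta$ lifts to $W^R$, with normal bundle $\cN(-R)$. For $z\in{\rm Supp}\,R$, the fiber of $W^R\to W$ over $\delta(z)$ is the vector space $\cN(-R)_z$. By (\ref{eqN}) it contains the fiber $\Theta^R_z$ of the rank $n$ bundle
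$$\Theta^R=(h^*\Omega|_{{\rm Supp}\,R})^\vee(-R).$$

The complement of the boundary in $W^R$ maps to $U$. Let $\tW^R$ be the normalization of $W^R$ in the pull-back of $V$. The group $G$ acts on $\tW^R$ with quotient $W^R$. The morphism $g$ lifts $\delta$ to $\delta_1\colon Z\to\tW^R$. We put $\delta_\sigma=\sigma\circ\delta_1$, and write $\tW=\tW^0$. For a divisor $R$ on $X$, we abbreviate $h^*R$ to $R$ in this notation.

\begin{lm}\label{lmtame}
Let $z\in Z$.

{\rm 1.} The inertia group $\Gamma_z$ of $\delta_1(z)\in\tW$ is contained in $P_y$.

{\rm 2.} If $\tW^R\to W^R$ is \'etale at $\delta_1(z)$, it is \'etale at every point above $\delta(z)\in W$.
\end{lm}

{\it Proof.} 1. Clearly $\Gamma_z\subset I_y$. Over the strict localization of $X$, the covering with group $I_y/P_y$ is tame. By Abhyankar's lemma it is obtained by taking $c$-th roots of monomials in the $t_i$, with $c$ prime to $p$. These monomials have $c$-th roots on the strict localization of $Z$ at $z$, so their orders along the $D'_a\ni z$ are divisible by $c$. On $W$ they are therefore units times $c$-th powers near $\delta(z)$. Hence $\Gamma_z$ has trivial image in $I_y/P_y$.

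2. By purity of the branch locus, that locus is a union of components of the boundary of $W^R$. A component that meets the fiber over $\delta(z)$ contains it, because the fiber is connected and each divisor $s_a=0$ is regular. Such a component contains the point $\delta(z)$ of $W^R$, and so is not in the branch locus.
\qed

\subsection{The generic points}\label{ssgen}

\begin{pr}\label{prgen}
Let $\zeta$ be the generic point of a component $D'_a$ that dominates a prime divisor $\eta$ of $Y$ above $D_i\subset X_k$. Assume that $G_\eta^{r+}=1$, where $r>0$, and that $R$ has multiplicity $re_{ia}$ along $D'_a$. Then $\tW^R\to W^R$ is \'etale above $\delta(\zeta)$. Its monodromy on $\Theta^R_{\bar\zeta}=\Theta^{(r)}$ is that of Theorem {\rm\ref{thmAS}}, up to a universal sign.
\end{pr}

{\it Proof.} Normalization commutes with completion. So we may replace $A$ and $W$ by their completions at $\zeta$ and $\delta(\zeta)$, and $V$ by $\Spec L$. Since $Q_0$ and its divisor are smooth, the composite $Z\to\Spec\cO_L\to Q_0$ extends to $A$ in such a way that the equation of the divisor becomes a unit times a power of $s_a$. This gives a morphism $W\to Q_0\times_{P_0}P$ over $\cO_{K_i}$ that carries $\delta$ into the inverse image of the section of $P$. The induced map
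$$\Omega^1_{P_0}(\log)\otimes\kappa(\zeta)\to\cN^\vee\otimes\kappa(\zeta)\to\Omega\otimes\kappa(\zeta)$$
is, up to sign, the isomorphism of Section \ref{ssram}.

Let $W'$ be the normalization of $W^R$ after the base change $K'/K_i$, and put $\Gamma={\rm Gal}(K'/K_i)$. We obtain a $\Gamma$-equivariant morphism $W'\to Q^{(r)}$, compatible with the identification of $\Theta^R_{\bar\zeta}$ with $\Theta^{(r)}$. Moreover $\tW^R=W'/{\rm Gal}(K'/L)$.

Let $w'$ be a geometric point of $W'$ above $\delta_1(\zeta)$. Its image in $Q^{(r)}$ is the specialization of the inclusion $L\to K'$. By Theorem \ref{thmAS}.1, an element of $\Gamma$ that fixes $w'$ acts trivially on $L$. Thus $\delta_1(\zeta)$ has trivial inertia group, and Lemma \ref{lmtame}.2 gives the first assertion.

Let $C'$ be the connected component through $w'$ of the inverse image of $\Theta^R_{\bar\zeta}$ in $W'$. Let $\Gamma'$ be its stabilizer, and $\Gamma'_0$ the kernel of the action of $\Gamma'$ on $L$. Then $C'$ maps onto a pointed connected component of each of the two coverings to be compared. The group $\Gamma'$ is transitive on the fibers of $C'\to\Theta^R_{\bar\zeta}$, and $\Gamma'/\Gamma'_0$ acts freely on both components. So $C'/\Gamma'_0$ maps to each of them by an equivariant universal homeomorphism. The two coverings are therefore isomorphic.
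\qed

The sign plays no role, and we ignore it.

\subsection{Purity}\label{sspur}

In positive characteristic, Abbes and Saito \cite{AS5} prove a statement like the following under an assumption on the inertia groups.

\begin{pr}\label{prpur}
Let $R=\sum r_iD_i$ be an effective $\Q$-divisor supported on $X_k$, with $h^*R$ integral. Assume that $G_\eta^{r_i+}=1$ for all $i$ and all $\eta$ above $D_i$. Then $\tW^R\to W^R$ is \'etale at every point above $\delta(Z)\subset W$.
\end{pr}

{\it Proof.} We may assume that $X$ is affine, that the $D_i$ are principal, and that $\Omega$ is free on the reduced support $B$ of $R$. Let $b$ be an equation of $B$.

Let $\cP_q$ be the quotient of $\cO_{W^R}$ by the $q$-th power of the ideal of $\delta$. It is a sheaf of $\cO_X$-algebras on $Z$. The kernel of $\cP_{q+1}\to\cP_q$ is the locally free sheaf ${\cal S}_q={\rm Sym}^q(\cN^\vee(R))$. As $V$ is \'etale over $U$, the map $g^*$ lifts uniquely to maps of $\cO_X$-algebras
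$$g_q\colon\Gamma(Y,\cO_Y)\to\Gamma(Z\setminus D',\cP_q).$$
It suffices to show that every $g_q$ has values in $\Gamma(Z,\cP_q)$. Indeed, the covering then splits over the completion of $W^R$ at each point of $\delta$. So it is \'etale along $\delta_1$, and Lemma \ref{lmtame}.2 applies.

This holds for $q=1$. Assume it for $q$, and take $f\in\Gamma(Y,\cO_Y)$. Locally on $Z$, subtract from $g_{q+1}(f)$ a regular lift of $g_q(f)$. The result is a meromorphic section $\phi$ of ${\cal S}_q$, well defined modulo regular sections. Let $\nu_a\ge0$ be its order of pole along $D'_a$. We must show that all $\nu_a$ vanish.

We have $\nu_a=0$ whenever the covering is \'etale at the generic point of $\delta_1(D'_a)$. By Lemma \ref{lmtame}.1 and Proposition \ref{prgen}, this holds if $h(D'_a)\not\subset B$ or if $h(D'_a)$ is a divisor. Suppose that
$$\epsilon=\max_{h(D'_a)\subset B}\ \nu_a/{\rm ord}_{D'_a}(b)$$
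is positive. Choose an integer $c>0$ such that $c\epsilon$ and $cR$ are integral. Then $b^{c\epsilon}\phi^c$ is a regular local section of ${\cal S}_{qc}$. Since $\epsilon>0$, its restriction to $B_Z=h^{-1}(B)_{\rm red}$ does not change when a regular section is added to $\phi$. By (\ref{eqN}) we obtain a global section
$$\theta\in\Gamma\bigl(B_Z,\ h^*({\rm Sym}^{qc}\Omega\otimes\cO(qcR))\bigr)$$
of a free sheaf.

We show that $\theta=0$. Let $Z\to Y'\to X$ be the Stein factorization. Each point $y'\in Y'$ above $B$ lies on a prime divisor above $B$. The strict transform $D'_a$ of that divisor meets the fiber $Z_{y'}$. It has $\nu_a=0$, so $\theta$ vanishes on it. The fiber $Z_{y'}$ is proper and connected and the sheaf is free, so $\theta$ vanishes at all points of $Z_{y'}$.

On the other hand, let $\zeta$ be the generic point of a component $D'_a$ where the maximum is attained. The space $\Omega^1_{Z/S}(\log D')\otimes\kappa(\zeta)$ has dimension $n$. So all but one of a suitable minimal set of equations of $Z$ in $A$ have independent logarithmic differentials at $\zeta$. Near $\zeta$ they cut out a thickening $A'\subset A$ of relative dimension $n$. For $A'$ the bundle $\cN$ has rank $n$, and (\ref{eqN}) is an isomorphism at $\zeta$.

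By smoothness, each infinitesimal neighborhood of $Z$ in $A$ retracts near $\zeta$ onto the corresponding one in $A'$, preserving the $s_a$. This induces a section of the restriction map from $\cP_{q+1}$ to the corresponding algebra for $A'$. By uniqueness, $g_{q+1}$ factors through this section. Hence the restriction of $\phi$ to $A'$ still has a pole of order $\nu_a$. It follows that $\theta(\zeta)\ne0$, a contradiction.
\qed

\subsection{The covering of the tangent space}\label{ssfib}

\begin{pr}\label{prfib}
In Proposition {\rm\ref{prpur}}, assume that $R$ satisfies condition {\rm(ii)} of Section {\rm\ref{ssalt}}. Let $z\in h^{-1}({\rm Supp}\,R)$, and assume that $M=M_{y,R}$ satisfies {\rm(a)} and {\rm(b)} of Definition {\rm\ref{dfclean}}. Let $\eta\ni y$ be a prime divisor above a component $D_i$ with $r_i>0$.

Then $\pi_1(\Theta^R_{\bar z},0)$ acts on the $\psi$-eigenspace of $G^{r_i}_\eta$ in $M$ by the Artin--Schreier character of a non-zero linear form, a specialization of $\rsw\,\psi$. Consequently its image $H$ is a $p$-group that commutes with $P_y$ and satisfies $M^H=0$. The connected components of $\tW^R\times_{W^R}\Theta^R_{\bar z}$ are affine spaces.
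\end{pr}

{\it Proof.} By Proposition \ref{prpur} we have a $G$-torsor on $\Theta^R$, trivialized along the zero section by $\delta_1$. Let $y'$ be the image of $z$ in the Stein factorization $Y'$. The bundle $\Theta^R$ is pulled back from $Y'$. So its restriction to the geometric fiber $Z_{\bar y'}$ is $Z_{\bar y'}\times{\mathbf A}^n$. That fiber is proper and connected. By the K\"unneth formula \cite[X, 1.7]{SGA1}, the monodromy on $\Theta^R_{\bar z}$ is the same at all its points.

Since $Y'$ is finite over the normal scheme $Y$, the divisor $\eta$ lifts to a prime divisor through $y'$. We may therefore assume that $z$ lies on its strict transform $D'_a$. Replace $D'_a$ by its normalization in a finite extension over which the forms $\rsw\,\psi$ are defined, and localize at a point above $z$. By (b), these forms are non-vanishing linear forms on $\Theta^R$ over this base.

We now have two locally constant sheaves on $\Theta^R$: the one defined by $M$, and the direct sum of the Artin--Schreier sheaves of the forms $\rsw\,\psi$, tensored with the eigenspaces. Both are trivialized along the zero section. They agree on the geometric generic fiber by Proposition \ref{prgen}. As the base is normal, they are isomorphic. This proves the first assertion.

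Hence $H$ is a $p$-group and $M^H=0$. By Theorem \ref{thmAS}.2, the group $G_\eta^{0+}$ preserves the eigenspaces, so it commutes with $H$. This holds for every $\eta\ni y$ above ${\rm Supp}\,R$, and the other wild inertia groups are trivial. Thus $H$ commutes with $P_y$. Finally, a connected component is defined by equations $t_b^p-t_b=l_b$ with linear forms $l_b$. It is a smooth connected commutative unipotent group killed by $p$, hence an affine space.
\qed

We return to a clean sheaf on the proper scheme $X$. For $z\in Z$ and a divisor $R'$ on $Z$, let $B^{R'}_z$ be the inverse image of $\delta_1(z)\in\tW$ in $\tW^{R'}$. The group $\Gamma_z$ acts on it, transitively on the geometric fibers over $W^{R'}$.

\begin{cor}\label{corloc}
Let $M'=M_{y,R}$ be non-zero.

{\rm 1.} If $R'\ge h^*R$ near $z$, the inertia group of every point of $B_z^{R'}$ acts trivially on $M'$.

{\rm 2.} Assume $R\ne0$, and let $\Gamma_0$ be the kernel of $\Gamma_z$ on $M'$. Then $(B^R_z\times_{W^R}\Theta^R_{\bar z})/\Gamma_0$ maps by a universal homeomorphism to a $\Gamma_z/\Gamma_0$-torsor on $\Theta^R_{\bar z}$, whose connected components are affine spaces. Its monodromy group $H_{z,R}\subset GL(M')$ is a $p$-group, commutes with $P_y$ and has no non-zero invariants.

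{\rm 3.} Assume $R\ne0$. Let $z'$ be a specialization of $z$, and $M_{y',R''}$ a non-zero summand of $M'$. Then the restriction of $H_{z,R}$ to $M_{y',R''}$ contains $H_{z',R''}$.
\end{cor}

{\it Proof.} Near the image of $y$, the scheme $Y/I_y$ is \'etale over $X$ and $M'$ defines a sheaf on the complement of $D$. We shrink it so that all components of the inverse image of $D$ pass through this point. The corresponding log product is $\tW/I_y$ near the image of $\delta_1(z)$, and is \'etale over $W$. Apply Propositions \ref{prpur} and \ref{prfib} to this sheaf. This gives 1. It also gives 2, because the image of $B_z^R$ is open and closed in the fiber of the covering that trivializes $M'$.

For 3, apply the same construction at $y'$. The summand defines a locally constant sheaf on $\Theta^{R''}$ near $z'$, trivialized along the zero section. Pull it back to the normalization of the closure of $z$. The monodromy group on the total space equals that on the geometric generic fiber, and it contains that on each special fiber.
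\qed

\section{The localized intersection product as an ordinary one}\label{sord}

We construct a thickening of codimension 1 in Section \ref{sshyp}, and use it to rewrite the Swan class in Section \ref{sscomp}.

\subsection{A thickening of codimension 1}\label{sshyp}

Let $A$ be the thickening constructed in Section \ref{ssthick}.

\begin{lm}\label{lmT}
There are a composite $T_0\to Z$ of affine space bundles, an open neighborhood $T\subset T_0$ of $E_T=E_Z\times_ZT_0$, and a thickening $\tT$ of $T$ with the following properties. The scheme $T$ is a principal divisor in $\tT$. The map $T\to Z$ extends to a morphism $\tT\to A$, and the divisors of $\tT$ are the pull-backs of the $\widetilde D'_a$.
\end{lm}

{\it Proof.} The scheme $A$ is affine over a product of projective spaces. By \cite{J} there is an affine space bundle $A_1\to A$ with $A_1$ affine. Put $T_1=Z\times_AA_1$. Choose a projective module on $T_1$ whose sum with the conormal module of $T_1\subset A_1$ is free. Write it as the kernel of a surjection $\cO^r\to{\cal Q}$ with ${\cal Q}$ projective. Then
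$$T_0=\Spec{\rm Sym}\,{\cal Q}\subset A_2=A_1\times{\mathbf A}^r$$
has free conormal module. After shrinking $A_2$ to an affine neighborhood, $T_0$ is defined by a regular sequence $f_1,\dots,f_c$.

Since $\pi$ vanishes on the reduced divisor $E_T$, we can write $\pi=\sum a_lf_l+b$, where $b$ vanishes on those $\widetilde D'_a$ for which $D'_a\subset E_Z$. At a point of $E_T$, the element $\pi$ and the $s_a$ form part of a regular system of parameters of $A_2$. So one of the $a_l$ is a unit there. Choose functions $u_l$ with $\sum a_lu_l=1$ on $E_T$, and define
$$\tT=\{f_l=\xi u_l\text{ for all }l\}\subset A_2\times{\mathbf A}^1,$$
where $\xi$ is the coordinate of ${\mathbf A}^1$.

The equation $\xi=0$ defines $T_0$. At a point of $E_T$ with maximal ideal ${\mathfrak m}$, the scheme $\tT$ is regular, and $\xi$ and the $s_a$ form part of a regular system of parameters. Moreover $\pi\equiv\xi$ modulo ${\mathfrak m}^2$ and the $s_a$. Since $k$ is perfect, $\tT$ is smooth over $S$ at this point and the $s_a$ have normal crossings relative to $S$. Replace $\tT$ by a connected open neighborhood of $E_T$ where this holds, and put $T=T_0\cap\tT$.
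\qed

From now on $W$, $W^R$, $\tW^R$ and $\delta_\sigma$ are formed with $T\subset\tT$ in place of $Z\subset A$. We use the same letters for divisors on $Z$ and their pull-backs to $T$, and for $z\in T$ we write $y$ for its image in $Y$. The immersion $\delta$ now has codimension $n$. So (\ref{eqN}) is an isomorphism on $E_T$, and $\Theta_z^R$ is the whole fiber of $W^R\to W$. Lemma \ref{lmtame} and Corollary \ref{corloc} remain true, by pull-back along $\tT\to A$.

\subsection{The Swan class}\label{sscomp}

We recall the definition in \cite{KS}. Put $Z^\circ=Z\setminus D'$. For $\sigma\ne1$ in $G$, let $\gamma_\sigma$ be the refined pull-back by $g\times g$ of the graph $\{(\sigma v,v)\}\subset V\times_SV$. Let $\cA$ be a closed subset of $(Z\times_XZ)^\sim\subset(Z\times_SZ)^\sim$ that contains the support of $\gamma_\sigma$ and meets the log diagonal $\Delta$ only in $E_Z$. For a coherent sheaf ${\cal G}$ on $\cA$, the localized intersection product is
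$$(({\cal G},\Delta))=[{\cal T}or_{2q}({\cal G},\cO_\Delta)]-[{\cal T}or_{2q+1}({\cal G},\cO_\Delta)]\qquad(q\gg0),$$
computed on $(Z\times_SZ)^\sim$. It induces a map $CH_n(\cA)\to CH_0(E_Z)$. Here we identify Chow groups with the graded pieces of Grothendieck groups, as our coefficients are rational. By \cite[Proposition 4.3.5]{KS}, this map kills the classes supported outside $Z^\circ\times_SZ^\circ$. Let $j_\sigma$ be its value on any extension of $\gamma_\sigma$.

The wild ramification locus of $V/U$ on $X$ lies in $E$ \cite[Corollary 2.6.2]{KS}. We take $Z$ to dominate a compactification of $V$ as in \cite[Theorem 5.3.7]{KS}. That theorem and \cite[Definitions 7.2.1 and 7.2.4]{KS} then give
\begin{equation}
\Sw_X\cF=\frac1{[Z:X]}\,h_*\sum_{\sigma\ne1}\bigl(m-t_M(\sigma)\bigr)j_\sigma.\label{eqSw}
\end{equation}
Here $t_M(\sigma)$ is the Brauer trace on $M$ of the $p$-part $\sigma_p$ of $\sigma$. The elements whose order is not a power of $p$ contribute nothing \cite[Corollary 7.1.3]{KS}. Transposition gives $j_\sigma=j_{\sigma^{-1}}$, so the convention for the graph is immaterial.

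Let $\cW=(Z\times_S\tT)^\sim$ be the log product for the divisors indexed by $a$. It is smooth over $Z$. The graph $\delta_Z\colon T\to\cW$ is a regular immersion of codimension $n$. The map $g$ induces a morphism $\cW\to\tW$ that carries $\delta_Z$ to $\delta_1$. Put $\cA_\sigma=\cW\times_{\tW}\delta_\sigma(T)$. By Lemma \ref{lmtame}.1, it meets $\delta_Z$ only in $E_T$ if $\sigma\ne1$.

\begin{pr}\label{prord}
Let $\sigma\ne1$. Let $\beta$ be a cycle class on $\cA_\sigma$ of dimension $\dim T$ that equals $\delta_\sigma^![\cW]$ outside the boundary. Then $\delta_Z^!\beta\in CH(E_T)$ is the pull-back of $j_\sigma$.
\end{pr}

{\it Proof.} The same construction with the thickening $A$ gives a closed subset of $(Z\times_XZ)^\sim$ that meets $\Delta$ only in $E_Z$. We enlarge $\cA$ to contain it. Then $\cA_\sigma\subset\cA\times_ZT$. Outside the boundary, $\beta$ is the pull-back of $\gamma_\sigma$, since both are the class of the derived fiber product over $V$. Pull-back to an open subscheme of a tower of affine space bundles is surjective on Chow groups. Applying this to the boundary of $\cA$, we see that $\beta$ is the pull-back of some extension of $\gamma_\sigma$.

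It remains to compare the two products. The scheme $(Z\times_ST)^\sim$ is flat over $(Z\times_SZ)^\sim$ and is the divisor $\xi=0$ in $\cW$. For a coherent sheaf ${\cal G}$ on $\cA$, let ${\cal T}_q$ and ${\cal T}'_q$ be the Tor sheaves of its pull-back and $\cO_{\delta_Z}$, computed on this divisor and on $\cW$ respectively. They are supported on $E_T$ and fit in a long exact sequence
$$\cdots\to{\cal T}'_q\to{\cal T}_q\to{\cal T}_{q-2}\to{\cal T}'_{q-1}\to\cdots.$$
As in \cite{Ho}, this gives $\sum(-1)^q[{\cal T}'_q]=[{\cal T}_{2q}]-[{\cal T}_{2q+1}]$ for large $q$ on the right. On graded pieces the left side is the Gysin map $\delta_Z^!$ \cite[Lemma 3.1.4]{KS}. The right side is the pull-back of $(({\cal G},\Delta))$.
\qed

\section{Computation of the Swan class}\label{scomp}

We transport cycles along the tower of dilatations defined by (\ref{eqRj}) in Section \ref{sslift}. In Section \ref{sstwo} we compute the contributions of the small slopes and of the large slopes. We add them in Section \ref{ssend}.

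\subsection{Lifts}\label{sslift}

Write $W_j=W^{R_j}$ and $\tW_j=\tW^{R_j}$, so that $W_{m+1}=W$. The morphisms $\varphi_j\colon W_j\to W_{j+1}$ are birational local complete intersection morphisms. By Corollary \ref{corloc}.1 and the faithfulness of $M$, the covering $\tW_1\to W_1$ is \'etale above $\delta(T)$. So the $\delta_\sigma\colon T\to\tW_1$ are disjoint regular immersions.

Let $\Sigma_j\subset E_T$ be the support of $R_j-R_{j+1}$. For a closed subset $C\subset T$, let $B_j(C)\subset\tW_j$ be the inverse image of $\delta_1(C)\subset\tW$. The morphism
$$\nu\colon B_j(C)\to B_{j+1}(C)\times_{W_{j+1}}W_j$$
is finite and surjective, and is an isomorphism outside $\Sigma_j$.

A {\it lift} of $b\in CH(B_{j+1}(C))$ is a class $b'\in CH(B_j(C))$ with $\nu_*b'=\varphi_j^!b$. Lifts exist because $\nu_*$ is surjective. Lifting repeatedly, we obtain a {\it complete lift} in $CH(B_1(C))$. Lifts are not unique, but the exact sequence of \cite[Example 1.8.1]{F} gives:
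\begin{itemize}
\item[($*$)] A class in $CH(B_j(C))$ killed by $\nu_*$ comes from a class in $CH(B_j(C\cap\Sigma_j))$ killed by $\nu_*$.
\end{itemize}

Let $C\subset E_T$ be connected and closed. Let $G_C$ be the subgroup generated by the groups $I_y$ for $z\in C$. A {\it piece} along $C$ is a subspace $M'\subset M$ that, for each $z\in C$, is a sum of some of the $M_{y,R}$. It is stable under $G_C$. Its {\it divisors} at $z$ are the germs of the corresponding $h^*R$. If $C\subset\Sigma_j$, then (\ref{eqspec}) shows that each piece decomposes into pieces
\begin{equation}
M'=M'^+\oplus M'^-,\label{eqpm}
\end{equation}
whose divisors are $\ge R_j$ and $\le R_{j+1}$ respectively. We have $\dim M^+=j$.

For a representation $M'$ of $G_C$, define
$$\lambda_{M'}\colon CH(B_1(C))\to CH(C),\qquad \lambda_{M'}(b)=\sum_{\sigma\in G_C}t_{M'}(\sigma)\,\delta_\sigma^!b.$$
The section $\delta_\sigma$ meets $B_1(C)$ above $z$ only if $\sigma\in\Gamma_z\subset P_y$. Hence $\lambda_{M'}$ commutes with push-forward from connected closed subsets of $C$. It is additive in $M'$.

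\subsection{Small slopes and large slopes}\label{sstwo}

\begin{lm}\label{lmsmall}
Let $M'$ be the trivial representation, or a piece along $C$ whose divisors are $\le R_{j+1}$. Let $b\in CH(B_j(C))$. Assume that $\nu_*b$ comes from a class $e$ on the subscheme
$$\delta_1(C)\times_{W_{j+1}}W_j=\varphi_j^{-1}(\delta(C)).$$
Then every complete lift $b_1$ of $b$ satisfies $\lambda_{M'}(b_1)=\dim M'\cdot\delta^!e$. In particular $\lambda_{M'}(b_1)=0$ if $\nu_*b=0$.
\end{lm}

{\it Proof.} Let $G_0$ be the kernel of $G_C$ on $M'$. Let $O\subset\tW_{j+1}/G_0$ be the locus where this scheme is \'etale over $W_{j+1}$. By Corollary \ref{corloc}.1, it contains the image of $B_{j+1}(C)$. It also contains the images $\bar\delta_\sigma(C)$ of the sections for $\sigma\in G_C$, since $G_0$ is normal in $G_C$. For $i\le j$, the inverse image of $O$ in $\tW_i/G_0$ is the normal scheme $O_i=O\times_{W_{j+1}}W_i$. Hence the finite map $B_i(C)\to O_i$ factors through $\nu$.

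It follows that the image of $b$ on $O_j$ is $e$, placed on the sheet $\bar\delta_1$. It also follows that the image of $b_1$ on $O_1$ is the Gysin pull-back of this class. The quotient map $\tW_1\to\tW_1/G_0$ is \'etale near the sections. So for $\sigma\in G_C$ we have
$$\sum_{\tau\in G_0}\delta_{\tau\sigma}^!b_1=\bar\delta_\sigma^!e.$$
The sections $\bar\delta_\sigma$ for distinct cosets are disjoint in $O$. The right side is therefore $\delta^!e$ if $\sigma\in G_0$, and $0$ otherwise. Since $t_{M'}$ is constant on the cosets of $G_0$, the assertion follows.
\qed

\begin{pr}\label{prlarge}
Let $1\le j\le m$. Let $M'$ be a piece along $C$ whose divisors are non-zero and $\ge R_j$ at every point of $C$. Then $\lambda_{M'}(b_1)=0$ for every complete lift $b_1$ of every class $b\in CH(B_j(C))$.
\end{pr}

{\it Proof.} We use noetherian induction on $C$ and, for fixed $C$, induction on $j$.

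First we show that $\lambda_{M'}(b_1)$ depends only on $b$. Apply ($*$) successively at the levels $j-1,\dots,1$. It shows that the difference of two complete lifts is a sum of complete lifts of classes $b'\in CH(B_i(C'))$ with $\nu_*b'=0$, where $i<j$ and $C'$ is a connected component of $C\cap\Sigma_i$. Decompose $M'$ along $C'$ as in (\ref{eqpm}), with the index $i$. The part $M'^+$ contributes $0$ by induction. The part $M'^-$ contributes $0$ by Lemma \ref{lmsmall}.

We thus have a linear map $\lambda\colon CH(B_j(C))\to CH(C)$. By induction it kills the classes supported over proper closed subsets of $C$. So we may assume that $C$ is irreducible, with generic point $z$. Then $\lambda$ factors through the Chow group of the generic fiber $B_z^{R_j}$. By additivity we may assume $M'=M_{y,R}$.

Suppose that $h^*R\ne R_j$ at $z$. Let $i<j$ be the largest index with $h^*R=R_i$ at $z$. Then $C\subset\Sigma_i$, and the divisors of $M'$ are $\ge R_i$ along $C$. The assertion follows from the induction hypothesis, applied to the lift of $b$ at level $i$. So we may assume that $h^*R=R_j$ at $z$.

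The group $\Gamma_z$ fixes $\delta_1(C)\subset\tW$ pointwise. It therefore acts on all the $B_i(C)$, compatibly with lifts. Let $\Gamma_0\subset\Gamma_1\subset\Gamma_z$ be the kernel on $M'$ and the inverse image of $H_{z,R}$. Let $b^0$ and $b^1$ be the averages of $b$ under $\Gamma_0$ and $\Gamma_1$. By Corollary \ref{corloc}.2, the $\Gamma_0$-invariant part of the Chow group of the geometric generic fiber is the Chow group of a disjoint union of affine spaces. The central subgroup $H_{z,R}$ of $\Gamma_z/\Gamma_0$ stabilizes each of them, so it acts trivially on that Chow group. Hence $b^0$ and $b^1$ agree on the geometric generic fiber. As the coefficients are rational, they agree on the generic fiber. Since $t_{M'}$ is invariant under $\Gamma_0$, we get
$$\lambda(b)=\lambda(b^0)=\lambda(b^1)=\frac1{|\Gamma_1|}\sum_\sigma\Bigl(\sum_{\tau\in\Gamma_1}t_{M'}(\tau\sigma)\Bigr)\delta_\sigma^!b_1.$$

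It remains to show that the inner sum is zero when $\sigma\in P_{y'}$ for some $z'\in C$. We may replace $M'$ by a summand $M''=M_{y',R''}$. By Corollary \ref{corloc}.3, the image of $\Gamma_1$ in $GL(M'')$ contains $H=H_{z',R''}$. This $p$-group commutes with $P_{y'}$, and $P_{y'}$ contains $\Gamma_1$ and $\sigma$. For $\rho$ in the image of $P_{y'}$ and $\tau\in H$ we have $(\tau\rho)_p=\tau\rho_p$. Therefore $\sum_{\tau\in H}t_{M''}(\tau\rho)$ is $|H|$ times the Brauer trace of $\rho_p$ on $(M'')^H$. That space is zero.
\qed

\subsection{The formula}\label{ssend}

\begin{thm}\label{thmmain}
If $\cF$ is clean on $X$, then $\Sw_X\cF=c_\cF$ in $CH_0(E)\otimes\Q(\zeta_{p^\infty})$.
\end{thm}

{\it Proof.} Put $\cW_j=\cW\times_{\tW}\tW_j$ and $\alpha_{m+1}=[\cW]$. Choose successively classes $\alpha_j\in CH(\cW_j)$ whose push-forward to $\cW_{j+1}\times_{W_{j+1}}W_j$ is $\varphi_j^!\alpha_{j+1}$. Put
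$$d_j=\delta_Z^!\alpha_j\in CH(B_j(T)).$$
Gysin maps commute with each other and with proper push-forward. So $d_{m+1}=[\delta_1]$, and $d_j$ is a lift of $d_{j+1}$. For $\sigma\ne1$, Proposition \ref{prord} applies to $\beta=\delta_\sigma^!\alpha_1$. It shows that the pull-back of $j_\sigma$ to $E_T$ is
\begin{equation}
\delta_Z^!\delta_\sigma^!\alpha_1=\delta_\sigma^!d_1.\label{eqj}
\end{equation}

Put $F_j=R_j-R_{j+1}$, and denote by the same letter the divisor $s^{F_j}=0$ on $W_j$. The ideal of $\varphi_j^{-1}(\delta)$ is the product of the ideals of $F_j$ and of $\delta$. The residual intersection formula \cite[Section 9.2]{F} gives
$$\varphi_j^![\delta]=[\delta]+e_j,\qquad e_j=\{c(\cN(-R_{j+1}))(1+F_j)^{-1}\cap[F_j]\}_{\dim T}.$$
For an effective divisor $R$ supported on $E_T$, put
$$c(R)=\sum_{q=1}^n(-1)^{q-1}c_{n-q}(\cN)\cap R^q\in CH(E_T).$$
This is the expansion of $c_n(\cN)-c_n(\cN(-R))$ as a polynomial without constant term in the components of $R$. Comparing polynomials, we find
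\begin{equation}
\delta^!e_j=c(R_j)-c(R_{j+1})\qquad\text{in }CH(E_T).\label{eqe}
\end{equation}

We claim that $d_1=[\delta_1]+\sum_{j=1}^mb_{j,1}$, where $b_{j,1}$ is a complete lift over $\Sigma_j$ of a class $b_j\in CH(B_j(\Sigma_j))$ with $\nu_*b_j=e_j$. Suppose that $d_{j+1}$ is the sum of $[\delta_1]$ and of iterated lifts of the $b_i$ for $i>j$. Lift each of these once more, and choose any $b_j$ with $\nu_*b_j=e_j$. The sum of these classes and $[\delta_1]$ is a lift of $d_{j+1}$. By ($*$), its difference from $d_j$ can be absorbed into $b_j$. The claim follows by descending induction.

Apply $\sum_{\sigma\ne1}(m-t_M(\sigma))\delta_\sigma^!$ to this decomposition. It kills $[\delta_1]$, since the sections are disjoint. Over a connected component of $\Sigma_j$ it equals $m\lambda_\Lambda-\lambda_{M^+}-\lambda_{M^-}$, where $\Lambda$ is the trivial representation. By Lemma \ref{lmsmall} and Proposition \ref{prlarge}, it sends $b_{j,1}$ to
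$$m\,\delta^!e_j-0-(m-j)\,\delta^!e_j=j\,\delta^!e_j.$$
With (\ref{eqe}) we obtain
$$\sum_{\sigma\ne1}(m-t_M(\sigma))\,\delta_\sigma^!d_1=\sum_{j=1}^mj\bigl(c(R_j)-c(R_{j+1})\bigr)=\sum_{j=1}^mc(R_j).$$

On $E_T$ the bundle $\cN$ is dual to $\Omega$. The pull-back $CH_0(E_Z)\to CH(E_T)$ is injective by homotopy invariance. So (\ref{eqj}) gives
$$\sum_{\sigma\ne1}(m-t_M(\sigma))\,j_\sigma=(-1)^{n-1}\sum_{q=1}^nc_{n-q}(h^*\Omega)\cap\sum_{j=1}^mR_j^q$$
in $CH_0(E_Z)$. The theorem follows from (\ref{eqSw}) and (\ref{eqrho}).
\qed

\begin{cor}\label{corcond}
Assume that ${\rm char}\,K=0$, that $U\subset X_K$ and that $\cF$ is clean on $X$. Then
$$\Sw_KH^*_c(U_{\bar K},\cF)=m\cdot\Sw_KH^*_c(U_{\bar K},\Lambda)+\deg c_\cF.$$
\end{cor}

{\it Proof.} Combine Theorem \ref{thmmain} with (0.1), which is \cite[Corollary 7.5.3]{KS}.
\qed

\section{The breaks of the cohomology}\label{sbreak}

In this section $\cF$ is clean of rank 1. We write $R=\sum r_iD_i$ for its Swan divisor and $\omega\in\Gamma(E,\Omega(R)|_E)$ for its refined Swan conductor. We show in Section \ref{sspull} that cleanliness is preserved by log \'etale pull-back. In Section \ref{ssphase} we apply Corollary \ref{corcond} to twists of $\cF$.

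\subsection{Log \'etale pull-back}\label{sspull}

\begin{lm}\label{lmpull}
Let $f\colon X_1\to X$ be proper, surjective and log \'etale, where $X_1$ is connected and regular and $f^{-1}(D)$ has simple normal crossings. Then $f^*\cF$ has Swan divisor $f^*R$ and refined Swan conductor $f^*\omega$. In particular it is clean.
\end{lm}

{\it Proof.} Choose one alteration $Z$ and one thickening for both $X$ and $X_1$. The map between the two log products is strict and log \'etale, hence \'etale. So the dilatations and their coverings agree along $\delta$.

The sheaf $f^*\cF$ is tame along the components not above $E$. Consider a component above $E$, and let $\zeta$ be the generic point of a divisor of $Z$ dominating it. Let $r$ be the multiplicity of $f^*R$ along this component, and $r'$ the Swan conductor of $f^*\cF$. By Propositions \ref{prpur} and \ref{prfib} on $X$, the covering of the dilatation of multiplicity $r$ is \'etale above $\zeta$. Its monodromy is the non-trivial character given by $f^*\omega$. If $r'>0$, Proposition \ref{prgen} on $X_1$ gives the same statement for the multiplicity $r'$ and the refined Swan conductor of $f^*\cF$. If $r'=0$, the covering is \'etale without dilatation.

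The tangent space at a larger multiplicity is contracted to a point at a smaller one. So a covering that is \'etale at one multiplicity has trivial monodromy at all larger ones. Hence $r=r'$ and the two forms agree.
\qed

\subsection{A stationary phase formula}\label{ssphase}

Assume that ${\rm char}\,K=0$, that $k$ is algebraically closed, that $U\subset X_K$ and that $(X,D)$ is log smooth over $S$. Put $d=n-1$ and write $X_k=\sum m_iD_i$. The sheaf $\bar\Omega$ of relative logarithmic differentials is locally free of rank $d$. On the reduced closed fiber there is an exact sequence
\begin{equation}
0\to\cO\xrightarrow{\ d\log\pi\ }\Omega\to\bar\Omega\to0.\label{eqrel}
\end{equation}
Let $\bar\omega$ be the image of $\omega$ in $\bar\Omega(R)|_E$.

\begin{thm}\label{thmbreak}
Assume that $\bar\omega$ has finitely many zeros, each lying on only one component of $X_k$. For a zero $x\in D_i$, put $s(x)=r_i/m_i$. Let $\mu(x)$ be $m_i$ times the length at $x$ of the zero scheme of $\bar\omega|_{D_i}$. Then for every $s>0$,
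$$\sum_q(-1)^{q-d}\dim H^q_c(U_{\bar K},\cF)^{(s)}=\sum_{s(x)=s}\mu(x).$$
\end{thm}

{\it Proof.} For $s\ge0$, put $a_s=\sum_q(-1)^q\dim H_c^q(U_{\bar K},\cF)^{(s)}$. Let $r>0$ be a rational number with denominator $e$ prime to $p$. Assume that $r$ is neither one of the $s(x)$ nor a break of one of the $H^q_c$. Put $K'=K(\pi^{1/e})$. By local class field theory \cite{Se}, there is a character $\theta$ of $G_{K'}$ of $p$-power order with Swan conductor $er$. Then
\begin{equation}
\frac1e\,\Sw_{K'}H^*_c(U_{\bar K},\cF\otimes\theta)=\sum_sa_s\max(r,s).\label{eqtw}
\end{equation}

The normalization of $X\otimes\cO_{K'}$ is log smooth over $\cO_{K'}$. A regular subdivision of its fan \cite[Section 10]{K3} gives a morphism $f\colon X_1\to X$ of degree $e$ as in Lemma \ref{lmpull}. We choose the subdivision so that $f^*R$ and $R_\theta=r\cdot{\rm div}(\pi)$ are locally comparable. By the functoriality of the refined Swan conductor \cite[Section 8.1]{KS}, the pull-back of $\theta$ is clean on $X_1$. Its divisor is $R_\theta$, and its refined Swan conductor is a generator of $\cO(R_\theta)$ times $d\log\pi$.

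We show that $f^*\cF\otimes\theta$ is clean with divisor $R'=\max(f^*R,R_\theta)$. Consider the sum of the two refined Swan conductors as a section of $\Omega(R')$, at a point $x_1$ of the closed fiber. If the two divisors differ near $x_1$, then one summand vanishes at $x_1$ and the other does not. If they agree near $x_1$, then $f(x_1)$ is not a zero of $\bar\omega$, because $r$ differs from all the $s(x)$. In that case the sum has non-zero image in $\bar\Omega(R')$. So the sum vanishes nowhere, as required.

By (\ref{eqrel}), the class (0.2) of $f^*\cF\otimes\theta$ is $(-1)^dc_d(\bar\Omega(R'))\cap R'$. Write $R'=R_\theta+R^+$. By specialization from the generic fiber, the part $R_\theta$ contributes $er\cdot(-1)^d\deg c_d(\bar\Omega|_{X_K})$ to the degree.

Near the support of $R^+$ we have $R'=f^*R$. So $f^*\bar\omega$ is a section of $\bar\Omega(R')$ on this support, and it localizes $c_d(\bar\Omega(R'))\cap R^+$ on the fibers over the zeros $x$. Near the fiber over $x\in D_i$, the divisor $R^+$ is the pull-back of $\max(r_i-rm_i,0)D_i$. By the projection formula, the part $R^+$ contributes
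$$e\cdot(-1)^d\sum_x\mu(x)\max(s(x)-r,0).$$

Now apply Corollary \ref{corcond} over $K'$ and compare with (\ref{eqtw}). We obtain
$$\sum_sa_s\max(r,s)=c_0+c_1r+(-1)^d\sum_x\mu(x)\max(s(x)-r,0),$$
where $c_0=\Sw_KH^*_c(U_{\bar K},\Lambda)$ and $c_1=(-1)^d\deg c_d(\bar\Omega|_{X_K})$ do not depend on $r$. Both sides are continuous and piecewise linear in $r$, and they agree on a dense subset of $(0,\infty)$. So they are equal. Comparing their changes of slope at $r=s$ gives $a_s=(-1)^d\sum_{s(x)=s}\mu(x)$.
\qed

\end{document}
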